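\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{con}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\MinA}{\mathrm{MinA}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Width Stability and Instability without Rotational Symmetry}
\author{Claude}
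\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the conjecture of Marques--Neves on the intrinsic flat stability of the min-max width of three-spheres. Counterexamples exist in every dimension $n\ge3$ and can be chosen of cohomogeneity one. We then prove the conjecture on $\bS^3$, with no assumption on symmetry, diameter or volume, when the Ricci curvature is bounded below by $-o(\eps^{-2})$, where $\eps$ is the deficit in the hypotheses. This rate is sharp.
\end{abstract}

\maketitle

\section{Introduction}

Positive scalar curvature forces a three-sphere to contain a minimal surface of controlled area. Marques and Neves \cite{MN} showed that a metric on $\bS^3$ with $\Ric>0$ and $\Scal\ge6$ has min-max width at most $4\pi$, and that only the unit round metric $g_{rd}$ attains this value. Write
\[
\MinA_g:=\inf\{\Vol_g^{n-1}(\Sigma):\Sigma\text{ is a closed embedded minimal hypersurface}\}.
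\]
Without any Ricci assumption, $g_{rd}$ is still the only metric on $\bS^3$ with $\Scal\ge6$ and $\MinA\ge4\pi$ \cite{MN,Song}. Marques and Neves conjectured that this rigidity is stable in the intrinsic flat ($\mathcal{IF}$) sense of Sormani--Wenger \cite{SW}; see \cite[Conjecture 9.1]{S} and \cite[Conjecture 1.1]{SS}.

\begin{con}\label{conj}
Let $g_k$ be metrics on $\bS^3$ with uniformly bounded diameter and volume such that
\[
\Scal_{g_k}\ge6(1-k^{-1})\quad\text{and}\quad\MinA_{g_k}\ge4\pi(1-k^{-1}).
\]
Then $(\bS^3,g_k)$ converges to $(\bS^3,g_{rd})$ in the $\mathcal{IF}$ sense.
\end{con}

Stufflebeam and Sweeney \cite{SS} proved this for rotationally symmetric metrics, in all dimensions $n\ge3$ and without the volume bound. In this paper we study what happens when the symmetry is dropped. Our first result is that the conjecture is false, and that the theorem of \cite{SS} already fails when $O(n)$ is replaced by another group acting with cohomogeneity one. Here $\omega_j$ is the volume of the unit $j$-sphere.

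\begin{mainthm}\label{t:A}
For every $n\ge3$ there are smooth $O(2)\times O(n-1)$-invariant metrics $g_k$ on $\bS^n$ with
\begin{itemize}
\item $\Scal_{g_k}\ge n(n-1)(1-k^{-1})$;
\item $\MinA_{g_k}\ge\omega_{n-1}(1-k^{-1})$;
\item $\diam_{g_k}(\bS^n)\le\pi+k^{-1}$ and $|\Vol_{g_k}(\bS^n)-\omega_n|\le k^{-1}$,
\end{itemize}
such that no subsequence converges to $(\bS^n,g_{rd})$ in the $\mathcal{IF}$ sense.

Moreover, if $n=3$ and $\lambda\in[0,1)$, there are metrics satisfying these three conditions which converge, in both the Gromov--Hausdorff and the $\mathcal{IF}$ sense, to the round sphere of radius $\lambda$. For $\lambda=0$ the limits are a point and the zero space.
\end{mainthm}

The examples are \emph{drawstrings}, a construction due to Kazaras and Xu \cite{KX1,KX2}, who used it to disprove several other stability statements. Shrinking all distances by means of many drawstrings also appears in \cite{KX2}, following Lee--Topping \cite{LT}. Kazaras and Xu show that $\MinA$ stays above \emph{some} positive constant along their sequences. Conjecture \ref{conj} requires the sharp constant, and this is our contribution to Theorem \ref{t:A}: we show that limits of minimal hypersurfaces remain stationary across the drawstring.

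Drawstrings have very negative Ricci curvature. Our second result says that a weak Ricci bound restores the conjecture. We write $\mathrm d_{\mathcal{VIF}}$ for the sum of the intrinsic flat distance and the absolute difference of the volumes.

\begin{mainthm}\label{t:B}
Fix $\delta>0$. There exists $\eta=\eta(\delta)>0$ such that if $0<\eps\le\eta$ and $g$ is any smooth metric on $\bS^3$ satisfying
\begin{itemize}
\item $\Scal_g\ge6(1-\eps)$;
\item $\MinA_g\ge4\pi(1-\eps)$;
\item $\Ric_g\ge-\eta\,\eps^{-2}$,
\end{itemize}
then $\mathrm d_{GH}((\bS^3,g),(\bS^3,g_{rd}))+\mathrm d_{\mathcal{VIF}}((\bS^3,g),(\bS^3,g_{rd}))\le\delta$.
\end{mainthm}

In particular, Conjecture \ref{conj} holds under any uniform lower Ricci bound, and then the bounds on diameter and volume are unnecessary. The earlier positive results known to us assume rotational symmetry \cite{SS} or positive sectional curvature; in the latter case Bamler and M\'aximo \cite{BM} obtain the stronger conclusion of $C^0$ closeness. For the positive mass theorem, stability under a fixed lower Ricci bound is due to Kazaras--Khuri--Lee \cite{KKL}.

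The order $\eps^{-2}$ is optimal, in the sense that the small constant $\eta$ cannot be replaced by a large one.

\begin{mainthm}\label{t:C}
For every small $\eps>0$ and every $D<\infty$ there is a rotationally symmetric metric $g$ on $\bS^3$ with
\begin{itemize}
\item $\Scal_g\ge6$, $\MinA_g\ge4\pi(1-\eps)$ and $\Ric_g\ge-64\,\eps^{-2}$;
\item $\diam_g(\bS^3)\ge D$ and $\Vol_g(\bS^3)\ge D$.
\end{itemize}
\end{mainthm}

The main tool for Theorem \ref{t:B} is Theorem \ref{t:hawking}, which bounds the Hawking mass of connected surfaces in terms of the width. It needs no Ricci bound, and it takes the place of the ODE estimate for the warping function in \cite{SS}. It shows that the Ricci flow cannot create stable minimal surfaces, which lets us apply the Marques--Neves estimate for the width along the flow for a definite time. It also controls the curvature of the flow down to the scale $\eps$.

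We leave one natural question open. Dong and Song \cite{DS} proved stability of the positive mass theorem after removing a set of small boundary area, and \cite{SS} contains a rotationally symmetric analogue for the width. We do not know whether that form of Conjecture \ref{conj} holds with neither symmetry nor a Ricci bound. Our examples do not contradict it.

The paper is organized as follows. Section \ref{s:back} collects background, and Section \ref{s:counter} proves Theorem \ref{t:A}. The Hawking mass bound is proved in Section \ref{s:hawking} and gives a non-collapsing estimate in Section \ref{s:apriori}. Theorems \ref{t:B} and \ref{t:C} are proved in Section \ref{s:stab}.

\subsection{A Comment on Notation}
Outside Section \ref{s:counter}, $M=\bS^3$, minimal surfaces are closed and embedded, and $C,c>0$ are universal constants which may change from line to line. We write $|\cdot|$ for volume or area, and $P(E)$ for the perimeter of a set $E$. Sets of finite perimeter are identified up to null sets. Domains are connected, and the mean curvature $H$ of a boundary is taken with respect to the outward normal.

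\section{Background and Preliminaries}\label{s:back}

\subsection{Min-Max Theory}
Let $g$ be a metric on $M$. The space $\cC_a=\{E\subset M:P(E)\le a\}$ is compact in the $L^1$ topology. We use the submodularity $P(E\cup F)+P(E\cap F)\le P(E)+P(F)$ and the regularity theory of almost minimizers of perimeter freely; see \cite{Mag}.

\begin{defn}[Width]
The width $W=W_g$ is the infimum of the numbers $a$ for which $\emptyset$ and $M$ lie in the same connected component of $\cC_a$.
\end{defn}

Clearly $g'\le\lambda g$ implies $W_{g'}\le\lambda W_g$. An \emph{$\eta$-chain} is a finite sequence of sets in which consecutive terms satisfy $|E\triangle E'|+P(E\triangle E')\le\eta$. We use the Almgren--Pitts theorem \cite{Pi} in the following form: if for every $\eta>0$ there is an $\eta$-chain from $\emptyset$ to $M$ in $\cC_{a+\eta}$, then $M$ contains a minimal surface of area at most $a$.

We also recall \cite[Proposition A.1]{MN}. If $\Scal\ge6$, a connected stable minimal surface has area at most $4\pi/3$. In any metric, a connected minimal surface of index one and genus $\gamma$ satisfies
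\begin{equation}\label{e:hersch}
\int_\Sigma\Ric(\nu,\nu)+|\mathrm{II}|^2\le8\pi\left\lfloor\tfrac{\gamma+3}{2}\right\rfloor .
\end{equation}

\begin{lem}\label{l:minmax}
There is a connected minimal surface of area at most $W$.
\end{lem}

\begin{proof}
This is a version of Pitts' interpolation argument. Fix $a>W$ and $\eta>0$. It suffices to show that if $F_j\to E$ in $\cC_a$, then some $F_j$ is joined to $E$ by an $\eta$-chain in $\cC_{a+\eta}$. Indeed, the classes of sets joined by such chains are then open in $\cC_a$, so $\emptyset$ and $M$ lie in the same class.

Put $\sigma=\eta/10$. Cover $M$ by finitely many coordinate balls $B_i$ such that $|B_i|$, $P(E;B_i)$ and the areas of all plane sections of $B_i$ are at most $\sigma$. Choose the radii so that the spheres $\partial B_i$ are null for all the perimeter measures and, by the coarea formula, the area of $(F_j\triangle E)\cap\partial B_i$ tends to $0$ along a subsequence. Let $Q_i=B_i\setminus\bigcup_{l<i}B_l$.

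Replace $F_j$ by $E$ in one cell at a time, starting with the cells where $P(F_j;Q_i)\ge P(E;Q_i)$. After each completed cell the perimeter is at most $a+o(1)$. Within a cell, make the replacement along thin slabs between parallel planes, choosing a direction in which no plane carries perimeter. This adds at most $2\sigma$ to the perimeter. For thin enough slabs, each step has $|\cdot|+P(\cdot)\le4\sigma+o(1)$.
\end{proof}

\begin{lem}[Small Sets]\label{l:small}
Suppose that $g$ has no stable minimal surface. For $0\le a<W$ the space $\cC_a$ has exactly two components. Call $E$ \emph{small} if it lies in the component of $\emptyset$ in $\cC_a$ for some, and hence every, $a\in[P(E),W)$. Then:
\begin{enumerate}[(a)]
\item if $P(E)<W$, exactly one of $E$ and $M\setminus E$ is small;
\item in $\cC_a$, the small sets and the other sets form two compact sets at positive distance;
\item if $E\subset F$, $F$ is small and $P(E)<W$, then $E$ is small;
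\item if $E,F$ are small and $P(E)+P(F)<W$, then $E\cup F$ is small.
\end{enumerate}
\end{lem}

\begin{proof}
The boundary of an $L^1$-local minimizer of $P$ is a stable minimal surface, so the only local minimizers are $\emptyset$ and $M$. Minimizing $P$ shows that each nonempty open and closed subset of $\cC_a$ contains one of them. Since $a<W$ and $\cC_a$ is compact, some open and closed subset contains $\emptyset$ but not $M$. It follows that this subset and its complement are both connected. They are exchanged by $E\mapsto M\setminus E$. This proves (a) and (b).

If (c) fails, minimize $P(E)+P(F)$ over pairs $E\subset F$ in $\cC_a$ with $F$ small and $E$ not small. Let $X$ be close to $E$. By (b), comparison with the pairs $(E,X\cup F)$ and $(X\cap F,F)$ gives $P(X\cup F)\ge P(F)$ and $P(X\cap F)\ge P(E)$. By submodularity $P(X)\ge P(E)$. So $E$ is a local minimizer, whence $E=F=M$, a contradiction.

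For (d), the map $X\mapsto E\cup X$ sends the component of $\emptyset$ in $\cC_{P(F)}$ to a connected subset of $\cC_{P(E)+P(F)}$ containing $E$ and $E\cup F$.
\end{proof}

The next lemma follows the arguments of \cite{MN}; see also \cite{MR,Song}.

\begin{lem}[Width and Ricci Flow]\label{l:flowwidth}
If $g$ has no stable minimal surface, then $\MinA_g=W_g$. If $g(t)$, $t\in[0,T]$, is a Ricci flow and no $g(t)$ has a stable minimal surface, then $W_{g(T)}\ge W_{g(0)}-16\pi T$.
\end{lem}

\begin{proof}
Let $\Sigma$ be any connected minimal surface with $|\Sigma|\le W$. Push it along its first Jacobi eigenfunction to obtain domains $\Omega_s$, increasing in $s\in[-2s_0,2s_0]$, with $\partial\Omega_0=\Sigma$. For small $s_0$ and $s\ne0$ we have $P(\Omega_s)<|\Sigma|$, and $\partial\Omega_s$ has $H>0$ when $s<0$ and $H<0$ when $s>0$.

We claim that $\Omega_{-s_0}$ is small. If not, minimize $P$ among the subsets $E\subset\Omega_{-s_0}$ with $P(E)<W$ that are not small. For $s\in[-2s_0,-s_0]$, the divergence theorem gives $P(E\cap\Omega_s)\le P(E)$, with equality only if $E\subset\Omega_s$. By continuity in $s$, these sets are not small. Hence $E\subset\Omega_{-2s_0}$, and $\partial E$ is a stable minimal surface, a contradiction. Likewise $M\setminus\Omega_{s_0}$ is small.

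Consequently, for any metric $g'\le\lambda g$ and any continuous path $(X_s)$ from $\Omega_{-s_0}$ to $\Omega_{s_0}$,
\begin{equation}\label{e:path}
W_{g'}\le\max\big\{\lambda P(\Omega_{-s_0}),\ \lambda P(\Omega_{s_0}),\ \sup\nolimits_sP_{g'}(X_s)\big\}.
\end{equation}
Taking $g'=g$ and $X_s=\Omega_s$ gives $|\Sigma|=W$. With Lemma \ref{l:minmax} this shows $\MinA=W$. Moreover $\Sigma$ has index one. Otherwise area is a strict maximum at $\Sigma$ in a two-parameter family, and a path going around $\Sigma$ would give $W<|\Sigma|$.

Now let $g=g(t_1)$. By the Gauss equation, Gauss--Bonnet and \eqref{e:hersch}, at time $t_1$ we have
\[
-\frac{d}{dt}|\Sigma|_{g(t)}=\int_\Sigma\Scal-\Ric(\nu,\nu)=8\pi(1-\gamma)+\int_\Sigma\Ric(\nu,\nu)+|\mathrm{II}|^2\le16\pi .
\]
Since $s_0$ may be arbitrarily small, \eqref{e:path} gives $W_{g(t)}\le W_{g(t_1)}+(16\pi+o(1))(t_1-t)$ as $t\nearrow t_1$. The function $t\mapsto W_{g(t)}$ is Lipschitz, so the claim follows.
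\end{proof}

\subsection{Inverse Mean Curvature Flow}
Let $(N^3,\hat g)$ be complete and noncompact with conical ends, and let $D\Subset N$ be a smooth domain. We use the following results of Huisken and Ilmanen \cite[Sections 1--5]{HI}.
\begin{enumerate}[({H}1)]
\item There is a proper, locally Lipschitz function $u$ with $D=\{u<0\}$ such that each $E_t=\{u<t\}$, $t>0$, minimizes $P(X)-\int_{X\setminus D}|\nabla u|$ among precompact $X\supset D$. Sublevel sets with this property are unique for as long as they are precompact.
\item Near a point $x\notin D$, $|\nabla u|$ is bounded in terms of $\sup H_{\partial D}$ and the metric on any fixed ball about $x$.
\item Each $E_t$ is connected and has $C^{1,\alpha}$ boundary. Put $E_0=D$, and let $E_t^+$ be the largest set of least perimeter among the precompact sets containing $E_t$. Then $\partial E_s\to\partial E_t^+$ in $C^1$ as $s\searrow t\ge0$, and $P(E_t)=e^tP(E_0^+)$ for $t>0$.
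\item Put $w(t)=\int_{\partial E_t}H^2$ for $t>0$, and $w(0)=\int_{\partial E_0^+}H^2$. For $0\le r<s$,
\[
w(s)\le w(r)+\int_r^s\Big(4\pi\chi(\partial E_t)-\int_{\partial E_t}\Scal-\tfrac12w(t)\Big)dt .
\]
\end{enumerate}

\subsection{Ricci Flow}
We use Shi's derivative estimates, Hamilton's compactness theorem, the Cheeger--Gromov--Taylor injectivity radius estimate, and the Hamilton--Perelman distance estimate. The last of these says that $|\Rm|\le C/t$ implies $d_{g(0)}\le d_{g(t)}+C'\sqrt t$. We also need the following result.

\begin{thm}[Simon {\cite[Theorem 1.9]{Si}}]\label{t:simon}
For every $v>0$ there are $T_0,C_0>0$ with the following property. If a closed three-manifold has $\Ric\ge-2\ell^{-2}$ and all its balls of radius $\ell$ have volume at least $v\ell^3$, then its Ricci flow exists on $[0,T_0\ell^2]$ and satisfies $\Ric\ge-C_0\ell^{-2}$ and $|\Rm|\le C_0/t$ there.
\end{thm}

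\subsection{Sormani--Wenger Intrinsic Flat Convergence}
We refer to \cite{SW} for the definitions. Three facts about closed oriented manifolds suffice for us.
\begin{enumerate}[({F}1)]
\item If $M_k\to M_\infty$ in the $\mathcal{IF}$ sense, then all these spaces embed isometrically in one metric space, in which the associated currents converge weakly \cite[Section 4]{SW}. By lower semicontinuity of mass, each point of $M_\infty$ is then a limit of points of $M_k$.
\item If uniformly bi-Lipschitz Riemannian distances on a fixed manifold converge uniformly, then they converge to the same limit in the Gromov--Hausdorff and $\mathcal{IF}$ senses \cite[Theorem A.1]{HLS}.
\item If $g_k\ge(1-o(1))g_\infty$, the diameters are bounded, and $\Vol(g_k)\to\Vol(g_\infty)$, then $\mathrm d_{\mathcal{VIF}}(g_k,g_\infty)\to0$ \cite{APS}.
\end{enumerate}

\section{Instability of the Width in all Dimensions}\label{s:counter}

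Theorem \ref{t:A} will follow from the next proposition. The shape of the metric is that of \cite{KX2}. We give an explicit version, because the proof of (iii) depends on its fine structure.

\begin{prop}[Drawstrings with Sharp $\MinA$]\label{p:draw}
Let $\Gamma\subset\bS^n$ be a finite disjoint union of great $(n-2)$-spheres, and let $L>0$. There are smooth metrics $g_T$, defined for large $T$, such that as $T\to\infty$:
\begin{enumerate}[(i)]
\item $e^{-2L}g_{rd}\le g_T\le e^{2(n-2)L+2}g_{rd}$, the metric induced on $\Gamma$ is $e^{-2L}g_{rd}|_\Gamma$, and $g_T\to g_{rd}$ smoothly on compact subsets of $\bS^n\setminus\Gamma$;
\item $\Scal_{g_T}\ge n(n-1)-o(1)$;
\item $\MinA_{g_T}\ge\omega_{n-1}-o(1)$.
\end{enumerate}
If $\Gamma$ is connected, $g_T$ is invariant under $O(2)\times O(n-1)$.
\end{prop}

\begin{proof}
In this proof $C$ depends only on $n,L,\Gamma$ and the cutoff function below. Put $m=n-2$, and let $r$ be the round distance to $\Gamma$. Near each component of $\Gamma$,
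\[
g_{rd}=g_\perp+g_\parallel,\qquad g_\perp=dr^2+\sin^2r\,d\theta^2,\qquad g_\parallel=\cos^2r\,g_{\bS^m},
\]
and both summands are smooth tensors. Let $h(r)=\cot r-m\tan r$. Fix $r_1$ so small that the $2r_1$-neighborhoods of the components are disjoint and $h\ge\frac3{4r}$ on $(0,r_1]$.

\emph{Step 1: the metric.} Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Put $\zeta(r)=\chi(2r/r_1)$, $\Lambda=n(n-1)e^{2mL+2}$, and
\[
u(r)=-L\Big(1-\chi\Big(\frac{\log(1/r)}T\Big)\Big),\qquad
\kappa(r)=\zeta(r)\int_0^r\frac{m(m+1)u'(s)^2+\Lambda\chi(e^Ts)}{2h(s)}\,ds .
\]
Define $g_T=g_{rd}$ on $\{r\ge r_1\}$, and on $\{r\le r_1\}$ set
\begin{equation}\label{e:metric}
g_T=e^{-2mu}\big(e^{2\kappa}dr^2+\sin^2r\,d\theta^2\big)+e^{2u}g_\parallel .
\end{equation}
We have $u=-L$ for $r\le e^{-2T}$ and $u=0$ for $r\ge e^{-T}$. Near $r=0$ the function $\kappa$ is smooth and even with $\kappa(0)=0$, so $g_T$ is smooth. Since $\int ru'^2\,dr\le C/T$, we find
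\begin{equation}\label{e:bounds}
0\le ru'\le\frac CT,\qquad0\le\kappa\le\frac CT,\qquad0\le r\kappa'\le\frac C{T^2}\ \ (r\le\tfrac{r_1}2),\qquad\kappa+r\kappa'\le Cr^2\ \ (r\le e^{-2T}).
\end{equation}
Also, $\kappa$ is a constant multiple of $\zeta$ for $r\ge2e^{-T}$. This proves (i).

\emph{Step 2: scalar curvature.} Put $\psi=e^{mu-\kappa}\le1$. The level sets of $r$ have unit normal $\psi\partial_r$. Their principal curvatures are $\psi(\cot r-mu')$ once and $\psi(u'-\tan r)$ with multiplicity $m$, so $H=\psi h$. The identity $\Scal=\Scal_{\mathrm{level}}-2\psi\partial_rH-H^2-|\mathrm{II}|^2$ gives
\begin{align*}
\Scal_{g_T}&=\psi^2\big[n(n-1)+2h\kappa'+2m(m+1)u'\tan r-m(m+1)u'^2\big]+m(m-1)\frac{e^{-2u}-\psi^2}{\cos^2r}\\
&\ge\psi^2\big[n(n-1)+2h\kappa'-m(m+1)u'^2\big].
\end{align*}
For $r\le e^{-T}$ this is at least $\psi^2\Lambda\ge n(n-1)$. For $r\ge e^{-T}$ we have $u=0$ and $h\kappa'\ge-C/T$. This proves (ii).

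\emph{Step 3: minimal hypersurfaces near $\Gamma$.} Let $S$ be a closed $g_T$-minimal hypersurface. Split its unit normal orthogonally into radial, angular and remaining parts, of lengths $\nu_r,\nu_\theta,\nu_\parallel$. For $X=\varphi(r)\partial_r$, the tensor $\frac12\mathcal L_Xg_T$ has eigenvalues
\[
\varphi'+\varphi(\kappa'-mu'),\qquad\varphi(\cot r-mu'),\qquad\varphi(u'-\tan r)\quad(m\text{ times}).
\]
Taking the trace over $S$, and using $\nu_r^2+\nu_\theta^2+\nu_\parallel^2=1$, we get
\[
\dv_SX=(\varphi'+\varphi\kappa')(1-\nu_r^2)+\varphi\big[(1-\nu_\theta^2)\cot r-(m+1)u'\nu_\parallel^2-(m-\nu_\parallel^2)\tan r\big].
\]
The point is that $u'$ only appears multiplied by $\nu_\parallel^2\le1-\nu_\theta^2$. As in Allard's boundary monotonicity argument \cite{All}, we test with a radial field. Take $\varphi=\zeta r/\sqrt{r^2+\rho^2}$ with $0<\rho\le r_1/2$. For large $T$ we have $(m+1)u'\le\frac1{4r}$, so $\int_S\dv_SX=0$ gives
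\[
\int_{S\cap\{r\le r_1/2\}}\varphi'(1-\nu_r^2)+\frac\varphi{2r}(1-\nu_\theta^2)\le C|S| .
\]
On $\{r\le\rho\}$ both $\varphi'$ and $\varphi/2r$ are at least $1/(3\rho)$, and $(1-\nu_r^2)+(1-\nu_\theta^2)\ge1$. Using this, and separately letting $\rho\to0$, we obtain
\begin{equation}\label{e:tube}
|S\cap\{r\le\rho\}|\le C\rho|S|,\qquad\int_{S\cap\{r\le r_1/2\}}\frac{\nu_r^2+\nu_\parallel^2}r\le C|S| .
\end{equation}

\emph{Step 4: stationarity across $\Gamma$.} Assume $|S|\le\omega_{n-1}$, and let $Y$ be any smooth vector field on $\bS^n$. Write
\[
g_T=e^{-2mu}\big(g_\perp+(e^{2\kappa}-1)dr^2\big)+e^{2u}g_\parallel
\]
and compute $\dv_SY=\frac12\mathrm{tr}_S\mathcal L_Yg_T$ on $\{r\le r_1/2\}$. There are four kinds of terms.
\begin{itemize}
\item The derivatives of $u$ contribute $-(m+1)Y(u)\nu_\parallel^2$, as in Step 3.
\item The derivative of $\kappa$ contributes $O(\kappa')$.
\item The tensors $\mathcal L_Yg_\perp$ and $\mathcal L_Yg_\parallel$ are bounded.
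\item The tensor $\mathcal L_Y(dr^2)$ is bounded, apart from an $O(1/r)$ multiple of the symmetric product of the unit radial and angular covectors. That product has trace $\pm\nu_r\nu_\theta$ over $S$.
\end{itemize}
Hence
\[
|\dv_SY|\le C_Y\Big(1+u'\nu_\parallel^2+\kappa'+\frac{\kappa\nu_r}r\Big).
\]
By \eqref{e:bounds} and \eqref{e:tube}, the integral of $u'\nu_\parallel^2$ over $S\cap\{r\le r_1/2\}$ is at most $C/T$. There are at most $CT$ dyadic scales between $e^{-2T}$ and $r_1$. Summing the first estimate in \eqref{e:tube} over all dyadic scales shows that the integrals of $\kappa'$ and $\kappa^2/r$ are also at most $C/T$. By Cauchy--Schwarz and \eqref{e:tube}, the integral of $\kappa\nu_r/r$ is at most $CT^{-1/2}$. Therefore
\begin{equation}\label{e:stat}
\int_{S\cap\{r\le\rho\}}|\dv_SY|\le C_Y(\rho+T^{-1/2}).
\end{equation}

Now let $T_j\to\infty$, and let $S_j$ be closed $g_{T_j}$-minimal hypersurfaces with $|S_j|\le\omega_{n-1}$. A subsequence converges on $\bS^n\setminus\Gamma$ to a varifold $\mathbf V$, which we extend by zero over $\Gamma$. By \eqref{e:tube}, its mass is $\lim|S_j|$. By \eqref{e:stat}, it is stationary in all of $(\bS^n,g_{rd})$.

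By \eqref{e:tube} again, each $S_j$ contains a point at a definite distance from $\Gamma$. The monotonicity formula shows that $\mathbf V$ has density at least $1$ at a limit of these points. The cone over $\mathbf V$ is stationary in $\mathbb R^{n+1}$. Its density at the vertex equals $\|\mathbf V\|(\bS^n)/\omega_{n-1}$ and is at least its density at any other point. Thus $\lim|S_j|\ge\omega_{n-1}$, which proves (iii).
\end{proof}

Embeddedness was not used, so (iii) also holds for immersed minimal hypersurfaces.

\begin{proof}[Proof of Theorem \ref{t:A}]
By (i), $\Vol(g_T)\to\omega_n$. The distances $d_{g_T}$ are equi-Lipschitz, and the round geodesic between a generic pair of points misses $\Gamma$. Hence $d_{g_T}\le d_{rd}+o(1)$ uniformly. So for any $\Gamma$, $L$ and $k$, the metric $g_k=g_T$ with $T$ large satisfies the three listed conditions, and its distance satisfies $d_k\le d_{rd}+k^{-1}$.

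First take $\Gamma$ connected and $L=k$. Then also $d_k(x,y)\le r(x)+r(y)+\pi e^{-k}+2k^{-1}$. Suppose that a subsequence converges to the unit sphere. By (F1), the six points $\pm e_1,\pm e_2,\pm e_3$ of the limit are limits of points of $(\bS^n,g_k)$. After passing to a subsequence, these points converge with respect to $d_{rd}$ to six points $x_{\pm1},x_{\pm2},x_{\pm3}$. Their mutual round distances are at least $\pi/2$, and $r(x_i)+r(x_{-i})\ge\pi$. So all six lie on the great circle $\{r=\pi/2\}$. This is impossible, since that circle has length $2\pi$.

Next let $n=3$, $\lambda\in(0,1)$ and $L=\log(1/\lambda)$. Choose a finite $k^{-1}$-net in $\bS^3$ and a great circle through each pair of its points. Generic great circles in $\bS^3$ are disjoint, so after moving each by less than $k^{-1}$ we may take their union as $\Gamma$. Then $\lambda d_{rd}\le d_k\le\lambda d_{rd}+10k^{-1}$. The bi-Lipschitz bounds in (i) do not depend on $k$, so (F2) gives convergence to the sphere of radius $\lambda$. A diagonal sequence gives the case $\lambda=0$.
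\end{proof}

\section{A Hawking Mass Bound \`a la Huisken--Ilmanen}\label{s:hawking}

In this section $g$ is a metric on $M=\bS^3$ with no stable minimal surface. For $D\subset M$ put
\[
\cA(D):=\inf\{P(F):F\supset D,\ F\text{ small}\},
\]
with $\cA(D)=W$ if there is no such $F$. The function $\cA$ is monotone under inclusion. If $\cA(D)<W$, the infimum is attained by Lemma \ref{l:small}(b), and we call a minimizer of largest volume a \emph{hull} of $D$.

Suppose that $D$ is smooth. A hull $F$ locally solves an obstacle problem, so $\partial F$ is $C^{1,1}$. It has $H=0$ away from $\partial D$, and $H=H_{\partial D}\ge0$ almost everywhere on $\partial F\cap\partial D$; see \cite[Section 1]{HI}.

\begin{thm}[Hawking Mass and Width]\label{t:hawking}
Let $g$ be a metric on $\bS^3$ with $\Scal\ge6$ and no stable minimal surface. Let $D$ be a smooth domain with $a:=\cA(D)<W$, and let $F$ be a hull of $D$. Then
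\[
\sqrt a\,\Big(16\pi-4a-\int_{\partial F}H^2\Big)\le\sqrt W\,(16\pi-4W).
\]
In particular, $W\le4\pi$.
\end{thm}

The idea is to run inverse mean curvature flow, allowing only jumps to small sets, until the area reaches $W$. Localizing the flow by attaching a conical end is a known device; see for instance \cite{Xu}. In asymptotically flat manifolds, Mazurowski and Zhu \cite{MZ} have used the flow to estimate min-max values.

\begin{proof}
\emph{Step 1: local flows.} A \emph{chamber} is a small smooth domain $\Omega\supset\overline D$ together with a complete metric $\hat g\ge g$ on $\Omega$ with conical ends. It is \emph{adapted} to a compact set $K\subset\Omega$ if $\hat g=g$ near $K$. Every compact subset of such a domain has an adapted chamber. By Lemma \ref{l:small}(c),
\begin{equation}\label{e:chamber}
P_{\hat g}(X)\ge P(X)\ge\cA(X)\qquad\text{for all }X\Subset\Omega .
\end{equation}
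A \emph{flow of length $T\ge0$} is a family $(E_t)_{0<t<T}$ such that for each $t$:
\begin{itemize}
\item $P(E_t)=\cA(E_t)=ae^t<W$;
\item the sets $E_s$, $s\le t$, are those given by (H1) in some chamber adapted to $\overline{E_t}$.
\end{itemize}
The second condition then holds in \emph{every} chamber adapted to $\overline{E_t}$. To see this, extend $\min(u,t)$ to the new chamber by the constant $t$. By \eqref{e:chamber} and submodularity, $P_{\hat g}(X\cap E_t)\le P_{\hat g}(X)$ for each competitor $X$. So intersecting with $E_t$ does not increase the functional in (H1), and it produces a competitor in the old chamber. Thus the $E_s$, $s\le t$, are minimizers in the new chamber, and uniqueness applies.

\emph{Step 2: a flow of length $T$ with $ae^T<W$ can be extended.} Put $E_T=\bigcup_{t<T}E_t$, or $E_0=D$ if $T=0$. By Lemma \ref{l:small}(b), $\cA(E_T)=ae^T$.

We first bound $|\nabla u|$ independently of $t<T$. Fix $r_0$ so that balls of radius $2r_0$ are small and have perimeter less than $(W-ae^T)/2$. If $x\in E_t$, then by Lemma \ref{l:small}(b) and (d) some small smooth domain contains $\overline{E_t}\cup\overline{B_{r_0}(x)}$. Step 1 and (H2), applied in a chamber adapted to this set, give the bound.

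Since $D$ is smooth, $P(X\cup D)\le P(X)+\Lambda|D\setminus X|$ for some $\Lambda$ and all $X$. By (H1), submodularity and the gradient bound, the same holds for all $E_t$ after increasing $\Lambda$. By lower semicontinuity it holds for $E_T$. Let $F_T$ be a hull of $E_T$, with $F_0=F$. For $X$ close to $F_T$,
\[
P(F_T)\le P(X\cup E_T)\le P(X)+\Lambda|F_T\triangle X| .
\]
So $F_T$ is almost minimizing and has $C^{1,\alpha}$ boundary. It is connected, because a component missing $E_T$ could be deleted. By Lemma \ref{l:small}(b), a thin smooth neighborhood of $\overline{F_T}$ is small. Hence there is a chamber with $\hat g=g$ on an open set $U\supset\overline{F_T}$.

Let $\hat E_s$ be the sets given by (H1) in this chamber. By Step 1 they equal $E_s$ for $s\le T$. By \eqref{e:chamber} and the maximality of the volume of $F_T$, we have $\hat E_T^+=F_T$. By (H3), for $s$ slightly larger than $T$ we have $\hat E_s\Subset U$ and $P(\hat E_s)=ae^s<W$. These sets are small by Lemma \ref{l:small}(c).

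It remains to check that $\cA(\hat E_s)=P(\hat E_s)$. Let $X_s$ be a hull of $\hat E_s$. Any limit of $X_s$ as $s\searrow T$ is small, contains $F_T$, and has perimeter at most $ae^T$. So it equals $F_T$. Away from $\hat E_s$, the set $X_s$ minimizes perimeter in balls of a fixed radius, by Lemma \ref{l:small}(b). The density estimates therefore give $X_s\Subset U$ for $s$ near $T$. Then $P(X_s)\ge P(\hat E_s)$, because $\hat E_s$ is outward minimizing in the chamber by (H1). This extends the flow.

By Zorn's lemma there is now a flow of length $T$, where $ae^T=W$, with $E_0^+=F$.

\emph{Step 3: monotonicity.} Let $Y_1,\dots,Y_j$ be the components of $M\setminus\overline{E_t}$. By Lemma \ref{l:small}(a) and (d), one of them, say $Y_1$, is not small. Then $M\setminus Y_1$ is small and contains $E_t$. So $P(Y_1)\ge\cA(E_t)=\sum_iP(Y_i)$, and $j=1$. As $E_t$ and its complement are connected and $M$ is simply connected, $\partial E_t$ is connected. Hence $\chi(\partial E_t)\le2$.

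Put $y(t)=16\pi-4ae^t-w(t)$. By (H4) and $\Scal\ge6$,
\[
y(s)-y(r)\ge\int_r^s\Big(2ae^t-8\pi+\tfrac12w(t)\Big)dt=-\frac12\int_r^sy(t)\,dt .
\]
So $e^{t/2}y(t)$ is nondecreasing, and $\sqrt a\,y(0)\le\sqrt{ae^t}\,(16\pi-4ae^t)$. Letting $t\nearrow T$ proves the inequality.

Finally, let $D$ be a geodesic ball whose radius tends to $0$. Then $a\to0$ and $\int_{\partial F}H^2\le\int_{\partial D}H^2$ stays bounded. This gives $W\le4\pi$.
\end{proof}

\begin{defn}
A metric on $\bS^3$ is \emph{$\eps$-admissible} if it has $\Scal\ge6$, no stable minimal surface, and $W\ge4\pi(1-\eps)$.
\end{defn}

For $\eps<2/3$, a metric with $\Scal\ge6$ and $\MinA\ge4\pi(1-\eps)$ is $\eps$-admissible, by Lemma \ref{l:minmax} and the area bound for stable surfaces. For an $\eps$-admissible metric, Theorem \ref{t:hawking} gives
\begin{equation}\label{e:willmore}
16\pi-4a-\int_{\partial F}H^2\le\frac{200\,\eps}{\sqrt a}.
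\end{equation}

\section{A Priori Volume Estimate}\label{s:apriori}

We now show that admissible metrics do not collapse at scales larger than $\eps$ on which the Ricci curvature is bounded below.

\begin{prop}\label{p:noncollapse}
There are universal constants $v_0,a_0>0$ with the following property. Suppose that $20\eps\le\ell\le1$ and that $g$ is $\eps$-admissible with $\Ric\ge-2\ell^{-2}$. Then:
\begin{enumerate}[(i)]
\item every ball of radius $\ell$ has volume at least $v_0\ell^3$;
\item every closed $C^{1,1}$ surface with $|H|\le3/\ell$ has area at least $a_0\ell^2$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $p\in M$ and write $B_r=B_r(p)$. Laplacian comparison and the divergence theorem give, for $r<r'$ and $X\supset B_r$,
\begin{equation}\label{e:laplace}
P(X\cup B_{r'})\le P(X)+2\ell^{-1}\coth(r/\ell)\,|B_{r'}\setminus X| .
\end{equation}
The nondecreasing function $r\mapsto\cA(B_r)$ tends to $0$ as $r\to0$ and equals $W$ for large $r$. It is left continuous by Lemma \ref{l:small}(b). It is right continuous by the same lemma and \eqref{e:laplace}, applied to a hull of $B_r$. So we can choose $r<r'$ with $\cA(B_r)=\ell^2/2$ and $\cA(B_{r'})<\ell^2$.

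We claim that $r<\ell$. Suppose not. Choose a smooth domain $U$ with $\overline{B_r}\subset U\Subset B_{r'}$. Choose a smooth function $h\le5/\ell$ with $h=5/\ell$ on $B_r$ and $h<H_{\partial U}$ along $\partial U$. Minimize $P(X)-\int_Xh$ over the sets $B_{\ell/2}\subset X\subset U$. Since $2\coth(1/2)<5$, \eqref{e:laplace} shows that a minimizer contains $B_r$. The boundary of $U$ is a strict barrier, so the minimizer has smooth boundary with $H=h$. Let $D$ be its component containing $B_r$. Then $\ell^2/2\le\cA(D)\le\ell^2$, and a hull of $D$ has $0\le H\le5/\ell$. Now \eqref{e:willmore} gives
\[
16\pi-29\le200\sqrt2\,\eps/\ell\le10\sqrt2,
\]
which is false. This proves the claim.

The ball $B_r$ lies in a small set, so $P(B_r)\ge\cA(B_r)=\ell^2/2$ by Lemma \ref{l:small}(c). As $r<\ell$, Bishop--Gromov gives $P(B_r)\le Cr^2$ and $|B_r|\ge c\,rP(B_r)$. Thus $r\ge c\ell$, and (i) follows.

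For a surface $\Sigma$ as in (ii), the Heintze--Karcher inequality bounds the volume of the $\ell$-neighborhood of $\Sigma$ by $C\ell|\Sigma|$. This neighborhood contains a ball of radius $\ell$, so (ii) follows from (i).
\end{proof}

\section{Stability of the Width: Proof of Theorems \ref{t:B} and \ref{t:C}}\label{s:stab}

Let $g(t)$ be the Ricci flow of an $\eps$-admissible metric, and put $\tilde g(t)=g(t)/(1-4t)$. By the maximum principle, $\Scal_{\tilde g(t)}\ge6$.

\begin{lem}[Persistence of Admissibility]\label{l:persist}
There is a universal $C_1$ with the following property. Suppose that $C_1\eps\le\ell\le1$, and that the flow exists on $[0,T]$, $T\le1/8$, with $\Ric_{g(t)}\ge-\ell^{-2}$. Then for all $t\in[0,T]$ the metric $\tilde g(t)$ is $2\eps$-admissible, and $W_{g(t)}\ge4\pi(1-\eps-4t)$.
\end{lem}

\begin{proof}
By Lemma \ref{l:flowwidth}, the conclusions hold for as long as no stable minimal surface has appeared. Connected stable minimal surfaces of $\tilde g(t)$ have area at most $4\pi/3$ and obey Schoen's curvature estimate. So the set of times at which one exists is closed. Suppose that it is nonempty, and let $\Sigma$ be a connected stable minimal surface at the first such time $t_0>0$.

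Work in $\tilde g(t)$ with $t$ slightly less than $t_0$. This metric is $2\eps$-admissible, and $\Sigma$ has $|\Sigma|\le5$ and $|H|\le1$. One side $D$ of $\Sigma$ is small. A hull of $D$ has perimeter $a\le5$ and $0\le H\le1$. So \eqref{e:willmore} gives $16\pi-25\le400\eps/\sqrt a$, that is, $a\le C\eps^2$. But $a\ge a_0\ell^2$ by Proposition \ref{p:noncollapse}(ii). This is a contradiction if $C_1$ is large.
\end{proof}

\begin{lem}[Curvature Estimate]\label{l:curv}
There are universal constants $T_1\in(0,1/8]$ and $c_1>0$ with the following property. Suppose that $g$ is $\eps$-admissible and $\Ric_g\ge-2\ell^{-2}$, where $\eps\le c_1\ell$ and $\ell\le c_1$. Then the flow exists on $[0,T_1]$, where it satisfies $\Ric\ge-C\ell^{-2}$, $|\Rm|\le C/t$, and the conclusions of Lemma \ref{l:persist}. Moreover, whenever $\eps\le c_1\sqrt t$,
\begin{equation}\label{e:decay}
t|\Rm|\le C\,\Theta(t)^{1/4},\qquad\text{where }\ \Theta(t):=t+(\eps/\sqrt t)^{1/4}.
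\end{equation}
\end{lem}

\begin{proof}
By Proposition \ref{p:noncollapse}(i), Theorem \ref{t:simon} applies with universal $T_0$ and $C_0$. Let $T^*\le T_1$ be maximal such that the flow exists on $[0,T^*]$ with $|\Rm|\le2C_0/t$. For small $c_1$ we have $T^*\ge T_0\ell^2$. Hence $\Ric\ge-C\ell^{-2}$ on $[0,T^*]$, and Lemma \ref{l:persist} applies there at the scale $\ell/\sqrt C$. The constants below do not depend on $T_1$ or $c_1$.

Fix $t\le T^*$, put $s=\sqrt t$, and assume that $\eps/s$ is smaller than a suitable universal constant. Work in $\tilde g(t)$. Shi's estimates give $|\nabla^j\Rm|\le C_js^{-2-j}$. Proposition \ref{p:noncollapse}(i), applied at the scale $cs$, shows that the injectivity radius is at least $cs$.

Put $\rho=s(\eps/s)^{1/4}$ and $D=B_\rho(p)$. This ball is small, since the concentric balls inside it have perimeter at most $C\rho^2<W$. Its boundary has $0<H\le3/\rho$. In normal coordinates,
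\[
H=\frac2\rho-\frac\rho3\Ric(v,v)+O\Big(\frac{\rho^2}{s^3}\Big),\qquad
\text{the area element is }\ \rho^2\Big(1-\frac{\rho^2}6\Ric(v,v)+O\Big(\frac{\rho^3}{s^3}\Big)\Big)dv .
\]
So a hull $F$ of $D$ satisfies
\[
\int_{\partial F}H^2\le\int_{\partial D}H^2=16\pi-\frac{8\pi}3\Scal(p)\rho^2+O(\rho^3/s^3).
\]
By Proposition \ref{p:noncollapse}(ii) at the scale $\rho$, we have $a_0\rho^2\le P(F)\le C\rho^2$. Now \eqref{e:willmore} gives $\Scal(p)\rho^2\le C(\rho^2+\eps/\rho+\rho^3/s^3)$. By the choice of $\rho$, and returning to $g(t)$, this says
\[
0<t\,\Scal\le C\,\Theta(t).
\]

We pass from scalar to Ricci curvature by interpolation; compare \cite{Wa}. On $[t/2,t]$ we have $0<\Scal\le C\Theta(t)/t$, and Shi's estimates give $|\partial_t^2\Scal|+|\nabla^4\Scal|\le Ct^{-3}$. Interpolating in time and along geodesics yields $|\partial_t\Scal|+|\nabla^2\Scal|\le C\Theta(t)^{1/2}t^{-2}$. Since $2|\Ric|^2=\partial_t\Scal-\Delta\Scal$, and $|\Rm|\le C|\Ric|$ in dimension three, \eqref{e:decay} follows for $t\le T^*$.

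Finally, $\eps/\sqrt{T^*}\le c_1/\sqrt{T_0}$. If $T_1$ and $c_1$ are small, \eqref{e:decay} therefore applies at $T^*$ and gives $|\Rm|\le C_0/T^*$. By maximality $T^*=T_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}]
Suppose that the theorem fails for some $\delta$, and take counterexamples with $\eta=1/k$. After rescaling by factors tending to $1$, we obtain $\eps_k$-admissible metrics $g_k$ with $\Ric\ge-2\ell_k^{-2}$, where $\ell_k\to0$ and $\eps_k/\ell_k\to0$. Choose $\tau_k$ and $\rho_k$ such that
\[
\eps_k/\sqrt{\tau_k}\to0,\qquad\sqrt{\tau_k}/\rho_k\to0,\qquad\rho_k/\ell_k\to0 .
\]
Lemma \ref{l:curv} applies to the flows $g_k(t)$.

\emph{Step 1: positive times.} After scaling, the last assertion of Theorem \ref{t:hawking} reads $W\cdot\min\Scal\le24\pi$. With Lemma \ref{l:persist}, this gives points $x_k$ such that
\[
\Scal_{g_k(T_1)}(x_k)\le\frac6{1-\eps_k-4T_1}.
\]
By Lemma \ref{l:curv}, Proposition \ref{p:noncollapse}(i) and Hamilton's compactness theorem, a subsequence of the flows, based at $x_k$, converges smoothly to a complete flow on $(0,T_1]$. In the limit, $v=\Scal-6/(1-4t)$ is nonnegative and vanishes at the base point at time $T_1$. It satisfies
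\[
\partial_tv=\Delta v+\tfrac23\Big(\Scal+\frac6{1-4t}\Big)v+2\big|\Ric-\tfrac13\Scal\,g\big|^2 .
\]
By the strong maximum principle, $v\equiv0$ and the limit is Einstein. It therefore has constant positive curvature. In particular it is compact, and hence diffeomorphic to $\bS^3$. After pulling back by diffeomorphisms, $g_k(t)\to(1-4t)g_{rd}$ smoothly for each $t\in(0,T_1]$.

\emph{Step 2: back to time $\tau_k$.} By \eqref{e:decay},
\[
\int_{\tau_k}^t\sup|\Ric_{g_k(t')}|\,dt'\le C\Big(t^{1/4}+(\eps_k/\sqrt{\tau_k})^{1/16}\Big).
\]
Letting $k\to\infty$ and then $t\to0$ shows that $g_k(\tau_k)\to g_{rd}$ in $C^0$.

\emph{Step 3: back to time $0$.} The lower Ricci bound along the flow and the distance estimate give
\begin{equation}\label{e:final}
g_k\ge e^{-C\tau_k/\ell_k^2}g_k(\tau_k)\ge(1-o(1))g_{rd},\qquad d_{g_k}\le(1+o(1))d_{rd}+C\sqrt{\tau_k}.
\end{equation}
Thus $d_{g_k}\to d_{rd}$ uniformly, which gives Gromov--Hausdorff convergence.

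By \eqref{e:final}, each round ball $B^{rd}_{\rho_k}(x)$ lies in a $g_k$-ball of radius $(1+o(1))\rho_k$. Since $\rho_k/\ell_k\to0$, Bishop's inequality bounds its $g_k$-volume by $(1+o(1))\frac43\pi\rho_k^3$. By Fubini's theorem,
\[
\Vol_{g_k}(\bS^3)\,\Vol_{g_{rd}}(B^{rd}_{\rho_k})=\int_{\bS^3}\Vol_{g_k}\big(B^{rd}_{\rho_k}(x)\big)\,d\Vol_{g_{rd}}(x)\le(2\pi^2+o(1))\tfrac43\pi\rho_k^3 .
\]
Together with \eqref{e:final}, this shows that $\Vol_{g_k}(\bS^3)\to2\pi^2$. Now (F3) gives $\mathcal{VIF}$ convergence. These conclusions are unaffected by the initial rescaling, so we have a contradiction.
\end{proof}

Finally, we show that thin spines of radius comparable to $\eps$ make the Ricci bound sharp.

\begin{proof}[Proof of Theorem \ref{t:C}]
Let $\sigma>0$ be small. Choose a smooth nondecreasing function $\mu(r)$ such that
\begin{itemize}
\item $\mu=0$ for $r\le\eps/8$ and $\mu=\eps/2$ for $r\ge\eps$;
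\item $\mu<r-r^3$ on $(0,\eps]$, and $\mu=r-r^3-\sigma$ on $[\eps/4,\eps/3]$.
\end{itemize}
Put $V=1-r^2-\mu/r$, and let $R$ be its first zero. This zero is simple, and $1-R^2=\eps/(2R)$. Doubling $V^{-1}dr^2+r^2g_{\bS^2}$ across $\{r=R\}$ gives a smooth metric $g$ on $\bS^3$. Its diameter and volume tend to infinity as $\sigma\to0$.

We have $\Scal=6+2\mu'/r^2\ge6$. The Ricci eigenvalues are $-V'/r$ and $-V'/(2r)+(1-V)/r^2$. Since $V'\le\mu/r^2\le1/r$, and $V'\le0$ for $r\le\eps/8$, we get $\Ric\ge-64\eps^{-2}$.

For $r\ge\eps$ we have $V\le R^2-r^2$, and $V\le1$ everywhere. Hence $g\ge(1-2\eps^2)g_R$, where $g_R=(1-r^2/R^2)^{-1}dr^2+r^2g_{\bS^2}$ is the round metric of radius $R$. A connected family of sets joining $\emptyset$ to $M$ contains a set of half the $g_R$-volume. The isoperimetric inequality therefore gives
\[
W_g\ge4\pi R^2(1-2\eps^2)\ge4\pi(1-\eps).
\]

By Lemma \ref{l:flowwidth}, it remains to exclude stable minimal surfaces when $\eps$ is small. Suppose that connected ones exist along a sequence $\eps\to0$. They have area at most $4\pi/3$. They meet the equator, because each open hemisphere is foliated by strictly mean convex spheres. Away from the poles the metrics converge smoothly to $g_{rd}$. So the surfaces subconverge there to a stationary varifold $\mathbf V$ with density at least $1$ at some point $x$ of the equator.

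Let $d$ be the round distance to $x$, and let $\rho<\pi/2$. On $B_\rho(x)$, the field $(\cos d-\cos\rho)\nabla d/\sin d$ has divergence at least $-1$ on every $2$-plane. It vanishes on $\partial B_\rho(x)$ and is asymptotic to $(1-\cos\rho)\nabla d/d$ at $x$. The first variation formula gives $\|\mathbf V\|(B_\rho(x))\ge2\pi(1-\cos\rho)$. For $\rho$ near $\pi/2$ this exceeds $4\pi/3$, a contradiction.
\end{proof}

\end{document}
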